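\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\lambda}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Stability of Yang-Mills blowup at the critical regularity]{Global-in-spacetime stability of singularity formation for Yang-Mills fields at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equivariant Yang-Mills equations on $(1+d)$-dimensional Minkowski space for all $d\geq5$. Glogi\'c proved that the self-similar blowup solution of Bizo\'n and Biernat is stable, globally in space and up to the blowup time, in a Sobolev norm above scaling. We prove stability in the scaling critical Sobolev space, and even in the larger critical Besov space which contains the blowup profile. The regularity cannot be lowered. We also show that the perturbed solutions continue through the singularity and beyond its Cauchy horizon for all time. The continuation is unique among solutions that stay pointwise close to the self-similar one, and the difference of the two scatters for perturbations in the critical Sobolev space. For smooth compactly supported perturbations, the continuation is $C^1$ away from the blowup point and smooth away from its future light cone.
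\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $A=A_\mu\,dx^\mu$ be an $\mathfrak{so}(d,\R)$-valued 1-form on the Minkowski space $\R^{1+d}$, with curvature $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]$. The hyperbolic Yang-Mills equations read
\begin{equation}\label{Eq:YM}
\partial^\mu F_{\mu\nu}+[A^\mu,F_{\mu\nu}]=0,\qquad \nu=0,\dots,d.
\end{equation}
They are invariant under the scaling $A\mapsto\la A(\la t,\la x)$, which preserves the $\dot H^{s_c}\times\dot H^{s_c-1}$-norm of $A[t]:=(A(t,\cdot),\partial_tA(t,\cdot))$ for
\[
s_c:=\tfrac d2-1.
\]
We work in the energy supercritical dimensions $d\geq5$, with \emph{equivariant} fields
\[
A_0=0,\qquad A_k(t,x)=u(t,|x|)\sigma_k(x),\qquad \sigma_k^{ij}(x)=\delta^j_kx^i-\delta^i_kx^j.
\]
For these, \eqref{Eq:YM} is equivalent to a radial wave equation in $d+2$ space dimensions,
\begin{equation}\label{Eq:Equiv}
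\partial_t^2u-\partial_r^2u-\frac{d+1}{r}\partial_ru=(d-2)u^2(3-r^2u).
\end{equation}
Bizo\'n and Biernat \cite{BB15} found the solutions
\[
u_T(t,r)=\frac{\alpha}{r^2+\beta(T-t)^2},\quad
\alpha=2+2\sqrt{\tfrac{d-4}{3(d-2)}},\quad \beta=\tfrac13\Big(2d-8+\sqrt{3(d-2)(d-4)}\Big).
\]
The field $A_T:=u_T\sigma$ is smooth on $\R^{1+d}\setminus\{(T,0)\}$. For $t<T$ it has the self-similar form
\[
A_T(t,x)=\frac1{T-t}\Phi\Big(\frac{x}{T-t}\Big),\qquad \Phi(y)=\frac{\alpha\,\sigma(y)}{|y|^2+\beta},
\]
and it is conjectured to describe the generic equivariant blowup \cite{BT01,Biz02,BB15}.

\subsection{The main result}
Glogi\'c \cite{Glo24} proved that $A_T$ is stable on $[0,T)\times\R^d$ under Schwartz perturbations that are small in $\dot H^s\times\dot H^{s-1}$ for both $s=s_c+\frac12$ and $s=s_c+1$. He pointed out in \cite[Remark 1.5]{Glo24} that this does not describe the solution at the blowup time, and that for this one needs to work at $s=s_c$. Donninger and Ostermann \cite{DO24} proved stability, in $H^k\times H^{k-1}$ for integers $k\geq s_c+\frac32$, in the regions $t<T+\kappa|x|$ with $\kappa<1$. They asked whether the solutions can be continued beyond the Cauchy horizon $t=T+|x|$. We settle both problems.

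Let $P_j$, $j\in\mathbb Z$, be the Littlewood-Paley projections, and let $\mc B_p:=\dot B^{s_c}_{2,p}\times\dot B^{s_c-1}_{2,p}$, with the norm
\[
\|(\varphi_0,\varphi_1)\|_{\mc B_p}:=\Big\|\big(\|P_j(\varphi_0,\varphi_1)\|_{\dot H^{s_c}\times\dot H^{s_c-1}}\big)_{j}\Big\|_{\ell^p(\mathbb Z)}.
\]
Thus $\mc B_2=\dot H^{s_c}\times\dot H^{s_c-1}\hookrightarrow\mc B_\infty$. The data $A_1[0]$ lie in $\mc B_\infty$, but not in $\mc B_p$ for $p<\infty$. By a \emph{solution} we mean an equivariant field $A=u\sigma$ such that $|x||A|$ is bounded and $u$, viewed as a radial function on $[0,\infty)\times\R^{d+2}$, satisfies \eqref{Eq:Equiv} and the initial condition in the sense of distributions.

\begin{theorem}\label{Thm:Main}
Let $d\geq5$. There are $\varepsilon,\varepsilon_0,C>0$, with $C\varepsilon\leq\min\{\varepsilon_0,\frac12\}$, for which the following is true. Let $(\varphi_0,\varphi_1)$ be equivariant, with
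\begin{equation}\label{Eq:Small}
\delta:=\|(\varphi_0,\varphi_1)\|_{\mc B_\infty}\leq\varepsilon.
\end{equation}
Then there are $T\in[1-C\delta,1+C\delta]$ and a solution $A=A_T+B$ on $[0,\infty)\times\R^d$, with $A[0]=A_1[0]+(\varphi_0,\varphi_1)$, that has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1mm]
\item \textup{(Orbital stability.)} For all $t\geq0$,
\[
\|B[t]\|_{\mc B_\infty}+\big\||\cdot|B(t,\cdot)\big\|_{L^\infty(\R^d)}\leq C\delta.
\]
\item \textup{(Uniqueness.)} If $\tilde A$ is a solution with the same data, and $|x||\tilde A-A_{\tilde T}|\leq\varepsilon_0$ almost everywhere for some $\tilde T>0$, then $\tilde T=T$ and $\tilde A=A$.
\item \textup{(Asymptotic stability.)} Suppose that $(\varphi_0,\varphi_1)\in\mc B_p$ for some $1\leq p<\infty$. Then $B[\cdot]\in C([0,\infty),\mc B_p)$,
\[
\sup_{t\geq0}\|B[t]\|_{\mc B_p}\leq C\|(\varphi_0,\varphi_1)\|_{\mc B_p},
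\]
and $B$ scatters to a free wave in $\mc B_p$ as $t\to\infty$. Moreover,
\begin{equation}\label{Eq:Pointwise}
\lim_{x\to0}\ \sup_{t\geq0}|x||B(t,x)|=0.
\end{equation}
If $p=2$, then for every $R>0$
\begin{equation}\label{Eq:Local}
\big(\la B(T-\la,\la\,\cdot),\la^2\partial_tB(T-\la,\la\,\cdot)\big)\to0\quad\text{in }H^{s_c}\times H^{s_c-1}(\B^d_R)\text{ as }\la\to0^+.
\end{equation}
\end{enumerate}
\end{theorem}

For smooth perturbations we obtain classical blowup with a convergence rate. No norm above scaling has to be small.

\begin{theorem}\label{Thm:Smooth}
Let $d\geq5$. There is $\omega\in(0,\frac18)$ such that, if $\varphi_0,\varphi_1\in C_c^\infty$ in Theorem \ref{Thm:Main}, then $A$ is of class $C^1$ away from the point $(T,0)$ and of class $C^\infty$ away from the cone $\{t=T+|x|\}$. Furthermore, for every $s>s_c+\omega$,
\begin{equation}\label{Eq:Rate}
(T-t)^{s-s_c}\big\|(A-A_T)[t]\big\|_{\dot H^s\times\dot H^{s-1}(\R^d)}\lesssim(T-t)^\omega,\qquad 0\leq t<T,
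\end{equation}
with a constant that depends on $s$ and on the data. In particular, $(T-t)A(t,(T-t)\,\cdot)\to\Phi$ uniformly on $\R^d$ as $t\to T^-$.
\end{theorem}

Up to the blowup time, smallness is only needed on a fixed ball.

\begin{corollary}\label{Cor:Local}
Let $(\varphi_0,\varphi_1)$ be an equivariant pair of Schwartz functions, of any size, which agrees on $\B_2^d$ with an equivariant $C_c^\infty$ pair satisfying \eqref{Eq:Small}. Then, for some $T$ with $|T-1|\leq C\varepsilon$, the classical solution with data $A_1[0]+(\varphi_0,\varphi_1)$ is smooth on $([0,T]\times\R^d)\setminus\{(T,0)\}$ and satisfies \eqref{Eq:Rate}.
\end{corollary}

The next result shows that the exponent $s_c$ is optimal, and that asymptotic stability fails for $p=\infty$.

\begin{proposition}\label{Prop:Sharp}
Let $d\geq5$.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1mm]
\item For $1\leq s<s_c$ there are equivariant $C_c^\infty$ perturbations of $A_1[0]$ whose $H^s\times H^{s-1}$-norms and classical lifespans both tend to zero.
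\item There are equivariant perturbations, arbitrarily small in $\mc B_\infty$, for which $T=1$ and $A$ is exactly self-similar on $[0,1)\times\R^d$, with a profile different from $\Phi$.
\end{enumerate}
\end{proposition}

\begin{remark}
Multiplication by a cutoff shows that the smallness assumption of \cite[Theorem 1.1]{Glo24} implies the hypothesis of Corollary \ref{Cor:Local}. The estimate \eqref{Eq:Rate} for $s\in[\frac{d-1}2,\frac d2]$ is the convergence statement of that theorem, except that our constant depends on the data.
\end{remark}

\begin{remark}
Theorem \ref{Thm:Main} describes the profile at the blowup time. By (i), the field $A(T,x)$ is within $C\delta|x|^{-1}$ of $\alpha|x|^{-2}\sigma(x)$ on all of $\R^d\setminus\{0\}$. Under the assumption of (iii),
\[
A(T,x)=\frac{\alpha+o(1)}{|x|^2}\,\sigma(x)\quad\text{as }x\to0,
\]
and $|y|\,|(T-t)A(t,(T-t)y)-\Phi(y)|\to0$ locally uniformly in $y$ as $t\to T^-$. In the setting of Theorem \ref{Thm:Smooth}, the curvature is continuous across the Cauchy horizon, and the field is smooth again inside it.
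\end{remark}

\begin{remark}
Equivariance is assumed throughout. We prove neither stability without symmetry nor the universality of $\Phi$ for large data. The rate $\omega$ is not explicit.
\end{remark}

\subsection{Related results and discussion}
Self-similar blowup for \eqref{Eq:YM} goes back to Cazenave, Shatah and Tahvildar-Zadeh \cite{CST98}. Stability of $A_T$ in the backward light cone was proved for $d=5$ in \cite{Don14,CDGH16}, and for all odd $d$ in \cite{Glo22}, which also solves the underlying spectral problem. Larger regions were treated in \cite{DO23,Glo24,DO24}. All these results concern regularities above scaling, and none reaches the Cauchy horizon.

Blowup stability at the critical regularity was initiated by Donninger \cite{Don17} for the energy critical wave equation. Donninger and Wallauch \cite{DW23,DW25} obtained it for corotational wave maps in dimensions three and four, and Wallauch \cite{Wal24} proved Strichartz estimates in similarity variables for general radial potentials. These works are set in the backward light cone and rest on an asymptotic construction of the resolvent.

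For the evolution away from a singularity, Bonk and Donninger \cite{BD26} proved forward stability of a self-similar wave map inside light cones. Sanwal, Sch\"orkhuber and Wallauch \cite{SSW26} proved forward stability results in the critical space on the whole space, for the cubic wave equation in six dimensions and for wave maps in four. In both papers the data are posed strictly after the singular time. Kadar and Kehrberger \cite{KK26} constructed singular solutions of nonlinear wave equations up to the Cauchy horizon, and extended them across it, non-uniquely and away from the axis. The use of critical Besov spaces for self-similar waves is due to Planchon \cite{Pla00}; see Germain \cite{Ger08} for wave maps. For wave maps, blowup stability without symmetry was recently established in \cite{DM26}.

\subsection{Comments on the proof of the main result}
The only spectral information we use is the linear stability theorem of \cite{Glo24}, in the single space of regularity $s_c+\frac14$. We deduce from it critical Strichartz estimates that hold through the singularity, without analyzing the resolvent.

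As in \cite{Don17}, and in many proofs of Strichartz estimates with a potential (e.g., \cite{BPST04}), we compare with the free flow. Place the singularity at the origin. The potential $V$ is smooth and homogeneous, so at time $t$ it mainly acts on frequencies of size $|t|^{-1}$, and it leaves a derivative to spare. Hence the difference between the perturbed and the free wave is more regular than the data. For $t<0$ it is therefore controlled by the known decay above scaling. For $t>0$ we control it slightly below scaling, by a bound that follows from the one for $t<0$ through symplectic duality. A related link between the two time directions, by conformal inversion, is used in \cite{BD26}.

We state the estimates with frequency envelopes, following Tao \cite{Tao01}. This covers all the spaces $\mc B_p$ at once and also propagates regularity. The nonlinear estimates use that multiplication by $|x|^2$ does not enlarge Fourier supports. As in \cite{Glo24}, the unstable mode is removed by a Lyapunov-Perron argument and the choice of $T$. Uniqueness follows from a weighted $L^2$ estimate, and smoothness inside the future cone from the scaling symmetry.

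\subsection{Notation and conventions}
We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and we set $\jb{x}=(1+|x|^2)^{1/2}$, $j_+=\max\{j,0\}$ and
\[
m(t):=\min\{|t|,|t|^{-1}\}.
\]
The symbol of $P_j$ is radial and supported in $2^{j-1}\leq|\xi|\leq2^{j+1}$. Elements of homogeneous spaces are understood as the sums of their Littlewood-Paley series. We call $f\in C^\infty(\R^n)$ a \emph{symbol of order $-k$} if $|\partial^\nu f|\lesssim_\nu\jb{x}^{-k-|\nu|}$ for all multi-indices $\nu$. Such a function lies in $\dot H^s$ whenever $s>\max\{0,\frac n2-k\}$. Functions on $\R^n$ are radial and real-valued, except for auxiliary functions in Section \ref{Sec:Unique}. Statement numbers from \cite{Glo24} refer to the arXiv version.

\section{Passage to similarity variables}

\subsection{The perturbation equation}
Let $n:=d+2\geq7$, so that $s_c=\frac n2-2\geq\frac32$. From now on $r=|x|$ for $x\in\R^n$, and $\Box=\partial_t^2-\Delta$. For $v(t,x)=u(t,|x|)$, equation \eqref{Eq:Equiv} becomes
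\begin{equation}\label{Eq:NLW}
\Box v=N_0(v):=(n-4)(3v^2-r^2v^3).
\end{equation}
Bochner's identity \cite[Chapter IV, \S3]{SW71} states that
\[
\mc F_{\R^d}[x_kf(|x|)](\xi)=-i\xi_k\,\mc F_{\R^{n}}[f(|\cdot|)](|\xi|).
\]
Hence the map $f(|\cdot|)\mapsto f\sigma$, from radial functions on $\R^n$ to equivariant forms on $\R^d$, intertwines radial Fourier multipliers and multiplies $L^2$-norms by a fixed constant. It thus identifies free waves, as well as all $\dot H^s$- and $\mc B_p$-norms. Also, $|x||f\sigma|$ is a constant multiple of $r^2|f|$. We may therefore work with \eqref{Eq:NLW}.

For $s\in J:=(1-\frac n2,\frac n2)$ let $\mc H^s$ be the radial subspace of $\dot H^s\times\dot H^{s-1}(\R^n)$. We denote its norm by $\|\cdot\|_s$, also for larger $s$, and we put
\[
s_\pm:=s_c\pm\tfrac14.
\]
We write $\mb w(t)=(w(t),\partial_tw(t))$. The free wave group $\mb U_0(t)$ is unitary on each $\mc H^s$, and the dilations
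\[
\mb D_\la(f_1,f_2):=\big(\la^2f_1(\la\,\cdot),\la^3f_2(\la\,\cdot)\big)\quad\text{satisfy}\quad\|\mb D_\la\mb f\|_s=\la^{s-s_c}\|\mb f\|_s.
\]
Let $v_*(t,x):=\alpha/(r^2+\beta t^2)$. It solves \eqref{Eq:NLW} in distributions on all of $\R^{1+n}$, because $\Box v_*-N_0(v_*)$ is supported at the origin and is homogeneous of degree $-4>-n-1$. Let $\mb f$ be the pair of profiles of $(\varphi_0,\varphi_1)$. We seek the solution in the form
\begin{equation}\label{Eq:Ansatz}
v(t,x)=T^{-2}(v_*+w)\big(\tfrac tT-1,\tfrac xT\big).
\end{equation}
Then $w$ has to solve, for $t\geq-1$,
\begin{equation}\label{Eq:Pert}
\Box w=Vw+N(w),\qquad \mb w(-1)=\mb D_T\mb f+\mb v_*(-1/T)-\mb v_*(-1),
\end{equation}
where
\[
V:=3(n-4)v_*(2-r^2v_*),\qquad N(w):=(n-4)(3w^2-3r^2v_*w^2-r^2w^3).
\]

\subsection{The linearized propagator}
Set $\mb V(t)(f_1,f_2):=(0,V(t)f_1)$.

\begin{lemma}\label{Lem:V}
Let $s,s'\in J$ with $|s-s'|\leq\frac12$. Then $\mb V(t):\mc H^s\to\mc H^{s'}$ is norm continuous in $t\neq0$, and
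\[
\|\mb V(t)\mb f\|_{s'}\lesssim|t|^{s-s'-1}\|\mb f\|_s.
\]
\end{lemma}

\begin{proof}
If $a,b\in(-\frac n2,\frac n2)$ and $a+b>0$, then $\|fh\|_{\dot H^{a+b-n/2}}\lesssim\|f\|_{\dot H^a}\|h\|_{\dot H^b}$; see \cite[Corollary 2.55]{BCD11}. Take $a=s$ and $b=\frac n2-1+s'-s$. As $V(1)$ is a symbol of order $-2$ and $b>\frac n2-2$, we have $V(1)\in\dot H^b$. Since $V(t,x)=t^{-2}V(1,x/|t|)$, the map $t\mapsto V(t)\in\dot H^b$ is continuous and $\|V(t)\|_{\dot H^b}=|t|^{s-s'-1}\|V(1)\|_{\dot H^b}$.
\end{proof}

Consequently, for $tt'>0$ the equation $\Box w=Vw$ has a propagator $\mb U(t,t')$ on each $\mc H^s$, $s\in J$. It is given by the Dyson series, so its realizations for different $s$ are consistent. In the similarity variables $\tau=-\ln|t|$, $y=x/|t|$ for $t<0$, the free and the perturbed flow become the semigroups
\[
\mb S_0(\tau):=\mb D_{e^{-\tau}}\mb U_0(1-e^{-\tau}),\qquad \mb S(\tau):=\mb D_{e^{-\tau}}\mb U(-e^{-\tau},-1).
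\]
We have $\|\mb S_0(\tau)\|_{\mc H^s\to\mc H^s}=e^{(s_c-s)\tau}$ and, by scale invariance,
\begin{equation}\label{Eq:US}
\mb U(t,t')=\mb D_{|t|}^{-1}\,\mb S\big(\ln(t'/t)\big)\,\mb D_{|t'|},\qquad t'\leq t<0.
\end{equation}
On test functions the generator of $\mb S_0$ acts as $\left(\begin{smallmatrix}-\Lambda-2&1\\ \Delta&-\Lambda-3\end{smallmatrix}\right)$, where $\Lambda=y\cdot\nabla$. The closure of this operator in $\mc H^{s_+}$ is a generator by \cite[Proposition 3.1]{Glo24}, so it is the generator of $\mb S_0$. Adding $\mb V(-1)$ gives the generator of $\mb S$. Thus $\mb S$ is the linearized semigroup of \cite{Glo24}.\footnote{In the formula for the potential in the arXiv version of \cite{Glo24}, the term $|\xi|^2\phi_0$ is misprinted as $|\xi|^2\phi_0^2$.} Its unstable mode is
\[
\mb g:=\partial_t\mb v_*(-1),
\]
whose components are symbols of order $-4$. In particular, $\mb g\in\mc H^{s_+}\cap\mc H^{s_-}$. The following is the case $s_1=s_2=s_+$ of \cite[Propositions 4.3 and 4.4]{Glo24}, which build on \cite{Glo22}.

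\begin{proposition}[Glogi\'c]\label{Prop:Glogic}
There are $\omega\in(0,\frac18)$ and a bounded projection $\mb P$ of $\mc H^{s_+}$ onto the span of $\mb g$, commuting with $\mb S(\tau)$, such that for $\tau\geq0$
\[
\mb S(\tau)\mb P=e^\tau\mb P,\qquad\|\mb S(\tau)(\mb I-\mb P)\mb f\|_{s_+}\lesssim e^{-2\omega\tau}\|\mb f\|_{s_+}.
\]
\end{proposition}

Note that $\mb P=\lim_{\tau\to\infty}e^{-\tau}\mb S(\tau)$ preserves real-valued functions. We fix this $\omega$ for the rest of the paper.

\section{The linear flow at the critical regularity}

\subsection{The flow away from the singularity}
We first derive from Proposition \ref{Prop:Glogic} a bound for positive times.

\begin{proposition}\label{Prop:Forward}
Let $1\leq s<\frac n2$. Then
\[
\|\mb U(t,t')\mb f\|_s\lesssim(t/t')^{1/8}\|\mb f\|_s,\qquad 0<t'\leq t.
\]
\end{proposition}

\begin{proof}
We claim that for all $a\in J$ with $a\leq s_+$,
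\begin{equation}\label{Eq:Low}
\|\mb S(\tau)\|_{\mc H^a\to\mc H^a}\lesssim e^{(\max\{1,s_c-a\}+\frac18)\tau}.
\end{equation}
For $a=s_+$ this follows from Proposition \ref{Prop:Glogic}. Suppose it holds for $a'$, and let $a\in J\cap[a'-\frac12,a']$. Write $\mb V=\mb V(-1)$, and let $*$ denote convolution on $[0,\infty)$. Combining the two Duhamel formulas $\mb S=\mb S_0+\mb S_0*\mb V\mb S$ and $\mb S=\mb S_0+\mb S*\mb V\mb S_0$ gives
\[
\mb S=\mb S_0+\mb S_0*\mb V\mb S_0+\mb S_0*\mb V\mb S*\mb V\mb S_0.
\]
By Lemma \ref{Lem:V}, $\mb V$ maps $\mc H^a$ to $\mc H^{a'}$ and $\mc H^{a'}$ to $\mc H^a$. So we may estimate each $\mb S_0$ on $\mc H^a$, and the factor $\mb S$ on the right on $\mc H^{a'}$. Since $s_c-a'\leq s_c-a$, this gives \eqref{Eq:Low} for $a$, and the claim follows by induction.

Take $a=1-s\in J$. Then $s_c-a\geq\frac32$, so \eqref{Eq:US} and \eqref{Eq:Low} yield
\[
\|\mb U(-t',-t)\|_{\mc H^{1-s}\to\mc H^{1-s}}\lesssim(t/t')^{1/8}.
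\]
As $V$ is even in time, $\mb U(t',t)$ obeys the same bound.

The form $\Omega(\mb f,\mb h)=\int(f_1h_2-f_2h_1)\,dx$ identifies $\mc H^{1-s}$ isometrically with the dual of $\mc H^s$. It is preserved by $\mb U_0$, and $\Omega(\mb V(t)\mb f,\mb h)+\Omega(\mb f,\mb V(t)\mb h)=0$. Hence it is preserved by $\mb U$, that is,
\[
\Omega(\mb U(t,t')\mb f,\mb h)=\Omega(\mb f,\mb U(t',t)\mb h).
\]
The proposition follows by duality.
\end{proof}

\subsection{Functional setup}
A positive sequence $c=(c_j)_{j\in\mathbb Z}$ is \emph{admissible} if $c_j\leq2^{\omega|j-k|}c_k$ for all $j,k$. It need not be bounded, and sums of admissible sequences are admissible. We set $c(t):=c_j$ for $2^{-j}\leq|t|<2^{1-j}$, so that
\begin{equation}\label{Eq:Slow}
c(2^{-j})=c_j,\qquad c(t)\lesssim m(t/t')^{-\omega}c(t').
\end{equation}
No implicit constant below depends on $c$. Let
\[
q:=\frac{2(n-1)}{n-3},\qquad\theta:=\frac1q=\frac12-\frac1{n-1}\in\big[\tfrac13,\tfrac12\big).
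\]
For a closed interval $I$, a pair $\mb w$ with first component $w$, and a function $F$, define
\begin{align*}
\|\mb w\|_{j,I}&:=\sup_{t\in I}\|P_j\mb w(t)\|_{s_c}+2^{(s_c-1+\theta)j}\|P_jw\|_{L^2(I,L^q)},\\
|F|_{j,I}&:=\|P_jF\|_{L^1(I,\dot H^{s_c-1})}.
\end{align*}
The Banach spaces $\mc E_c$, $\mc X_c(I)$ and $\mc Y_c(I)$ are given by the norms
\[
\|\mb f\|_{\mc E_c}:=\sup_j\frac{\|P_j\mb f\|_{s_c}}{c_j},\qquad\|\mb w\|_{\mc X_c}:=\sup_j\frac{\|\mb w\|_{j,I}}{c_j},\qquad\|F\|_{\mc Y_c}:=\sup_j\frac{|F|_{j,I}}{c_j}.
\]
In $\mc X_c(I)$ we also require each $P_j\mb w$ to be continuous in time. For $c\equiv1$ we omit the index, so that $\mc E=\mc B_\infty$. Since $\omega<\frac14$, we have
\[
\mc H^{s_+}\cap\mc H^{s_-}\subset\mc E_c\subset\mc H^{s_+}+\mc H^{s_-},\qquad\mc X_c(I)\subset C(I,\mc H^{s_+}+\mc H^{s_-}).
\]

The endpoint Strichartz estimate of Keel and Tao \cite{KT98} says that for $n\geq4$ we have $\|e^{it|\nabla|}P_0f\|_{L^2(\R,L^q)}\lesssim\|f\|_{L^2}$. By scaling and Minkowski's inequality, the solution of $\Box w=F$ with $\mb w(t_0)=\mb f$, $t_0\in I$, therefore satisfies
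\begin{equation}\label{Eq:Strichartz}
\|\mb w\|_{j,I}\lesssim\|P_j\mb f\|_{s_c}+|F|_{j,I}.
\end{equation}
Bernstein's inequality gives
\begin{equation}\label{Eq:Bernstein}
\|P_jw\|_{L^2(I,L^{n-1})}\lesssim2^{\theta j}\|\mb w\|_{j,I}.
\end{equation}
Radial functions obey $\|r^{\frac n2-s}f\|_{L^\infty}\lesssim\|f\|_{\dot H^s}$ for $\frac12<s<\frac n2$; see \cite{CO09}. With $s=s_\pm$ and \eqref{Eq:Slow}, this gives
\begin{equation}\label{Eq:Radial}
r^2|P_jw(t,x)|\lesssim m(2^jr)^{1/4}\|\mb w\|_{j,I},\qquad r^2\sum_j|P_jw(t,x)|\lesssim c(r)\|\mb w\|_{\mc X_c}.
\end{equation}

\begin{lemma}\label{Lem:Profile}
We have $\mb v_*\in\mc X(\R)$. Moreover, $\|\mb v_*\|_{j,[-1,t]}\lesssim_M\jb{2^jt}^{-M}$ for all $M\geq0$ and $t\in[-1,0)$.
\end{lemma}

\begin{proof}
Derivatives of $v_*$ of order $k$ are $O((r+|t|)^{-2-k})$. Hence, uniformly in $t$, each component of $\mb v_*(t)$ is the sum of an $L^1$ function and a function with high derivatives in $L^2$. So $\|P_0\mb v_*(t)\|_{s_c}$ is bounded, and it is $O(|t|^{-M})$ because $\|P_0f\|_{L^2}\lesssim\|\nabla^kf\|_{L^2}$ for every $k$. By scaling and Bernstein's inequality,
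\[
\|P_j\mb v_*(t)\|_{s_c}+2^{(s_c-1+\theta)j}\,2^{-j/2}\|P_jv_*(t)\|_{L^q}\lesssim_M\jb{2^jt}^{-M}.
\]
Both bounds follow. Continuity of $P_j\mb v_*$ follows from dominated convergence.
\end{proof}

\subsection{Strichartz estimates through the singularity}
For $t\neq0$ put
\[
K(t,\mb f):=\inf\big\{|t|^{1/4}\|\mb f^+\|_{s_+}+|t|^{-1/4}\|\mb f^-\|_{s_-}:\ \mb f=\mb f^++\mb f^-\big\}.
\]

\begin{lemma}\label{Lem:K}
We have $K(t,\mb f)\lesssim c(t)\|\mb f\|_{\mc E_c}$. If $\mb w\in C(I\setminus\{0\},\mc H^{s_+}+\mc H^{s_-})$ and $K(t,\mb w(t))\leq c(t)$, then
\begin{equation}\label{Eq:Vw}
\|\mb V(t)\mb w(t)\|_{s_\pm}\lesssim|t|^{-1\mp\frac14}c(t)\qquad\text{and}\qquad\|Vw\|_{\mc Y_c(I)}\lesssim1.
\end{equation}
In particular, $\|Vw\|_{\mc Y_c}\lesssim\|\mb w\|_{\mc X_c}$.
\end{lemma}

\begin{proof}
Splitting $\mb f$ at the frequency $|t|^{-1}$ gives $K(t,\mb f)\lesssim\sum_jm(2^jt)^{1/4}\|P_j\mb f\|_{s_c}$, so the first claim follows from \eqref{Eq:Slow}. The first bound in \eqref{Eq:Vw} is Lemma \ref{Lem:V} for $s,s'\in\{s_+,s_-\}$. Using it with both signs, we get
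\[
|Vw|_{j,I}\lesssim\int_\R m(2^jt)^{1/4}c(t)\,\frac{dt}{|t|}\lesssim c_j\int_\R m(2^jt)^{\frac14-\omega}\,\frac{dt}{|t|}\lesssim c_j.\qedhere
\]
\end{proof}

We can now prove the main linear estimate.

\begin{proposition}\label{Prop:Linear}
Let $I=[-1,\infty)$, let $c$ be admissible, and let $\mb h\in\mc E_c$, $F\in\mc Y_c(I)$. There is exactly one pair $\mc L(\mb h,F):=(\mb w,\gamma)\in\mc X_c(I)\times\R$ such that
\begin{equation}\label{Eq:Duhamel}
\mb w(t)=\mb U_0(t+1)(\mb h-\gamma\mb g)+\int_{-1}^t\mb U_0(t-t')\big(0,(Vw+F)(t')\big)\,dt',\qquad t\in I.
\end{equation}
The linear map $\mc L$ does not depend on $c$, and
\[
\|\mb w\|_{\mc X_c}+|\gamma|/c_0\lesssim\|\mb h\|_{\mc E_c}+\|F\|_{\mc Y_c}.
\]
The same holds on $[0,\infty)$, with initial time $0$ and with $\gamma=0$.
\end{proposition}

\begin{proof}
Assume that $\|\mb h\|_{\mc E_c}+\|F\|_{\mc Y_c}\leq1$. Let $w_0$ solve $\Box w_0=F$ with data $\mb h$ at the initial time, and let $\mb G:=\mb V\mb w_0$. By \eqref{Eq:Strichartz} and Lemma \ref{Lem:K},
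\[
K(t,\mb w_0(t))\lesssim c(t),\qquad\|\mb G(t)\|_{s_\pm}\lesssim|t|^{-1\mp\frac14}c(t).
\]
We look for $w=w_0+w_1$, where $\Box w_1-Vw_1=Vw_0$.

\emph{Step 1: the interval $[-1,0]$.} The function $\mb H(\tau):=e^{-\tau}\mb D_{e^{-\tau}}\mb G(-e^{-\tau})$ satisfies $\|\mb H(\tau)\|_{s_+}\lesssim c(e^{-\tau})$. Define
\[
\Psi(\tau):=\int_0^\tau\mb S(\tau-\tau')(\mb I-\mb P)\mb H(\tau')\,d\tau'-\int_\tau^\infty e^{\tau-\tau'}\mb P\mb H(\tau')\,d\tau'.
\]
By Proposition \ref{Prop:Glogic} and \eqref{Eq:Slow},
\[
\|\Psi(\tau)\|_{s_+}\lesssim\int_0^\infty e^{-2\omega|\tau-\tau'|}c(e^{-\tau'})\,d\tau'\lesssim c(e^{-\tau}).
\]
In particular, $\Psi(0)=-\gamma\mb g$ with $|\gamma|\lesssim c_0$, and so $\|\gamma\mb g\|_{\mc E_c}\lesssim1$. Set $\mb w_1(t):=\mb D_{|t|}^{-1}\Psi(-\ln|t|)$. Then $|t|^{1/4}\|\mb w_1(t)\|_{s_+}\lesssim c(t)$ and, by \eqref{Eq:US},
\[
\mb w_1(t)=-\gamma\mb U(t,-1)\mb g+\int_{-1}^t\mb U(t,t')\mb G(t')\,dt'.
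\]
Therefore $\mb w=\mb w_0+\mb w_1$ satisfies \eqref{Eq:Duhamel} on $[-1,0)$, and $K(t,\mb w(t))\lesssim c(t)$. Lemma \ref{Lem:K} gives $\|Vw\|_{\mc Y_c([-1,0])}\lesssim1$. By \eqref{Eq:Strichartz}, the right-hand side of \eqref{Eq:Duhamel} extends $\mb w$ to $t=0$, with $\|\mb w\|_{\mc X_c([-1,0])}\lesssim1$.

\emph{Step 2: the interval $[0,\infty)$.} Now let the initial time be $0$, and set
\[
\mb w_1(t):=\int_0^t\mb U(t,t')\mb G(t')\,dt'.
\]
Since $s_-\geq1$ and $\frac18+\omega<\frac14$, Proposition \ref{Prop:Forward} and \eqref{Eq:Slow} give
\[
\|\mb w_1(t)\|_{s_-}\lesssim\int_0^t(t/t')^{1/8}(t')^{-3/4}c(t')\,dt'\lesssim t^{1/4}c(t).
\]
In particular, $\mb w_1(t)\to0$ in $\mc H^{s_-}$ as $t\to0$. So $\mb w=\mb w_0+\mb w_1$ satisfies the Duhamel formula starting from $t=0$. Again $K(t,\mb w(t))\lesssim c(t)$, and we conclude as before that $\|\mb w\|_{\mc X_c([0,\infty))}\lesssim1$. Applying this with the data $\mb w(0)$ from Step 1 proves existence on $I$.

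\emph{Step 3: uniqueness.} Let $(\mb w,\gamma)$ solve \eqref{Eq:Duhamel} with $\mb h=0$ and $F=0$. By \eqref{Eq:Vw}, $\mb w\in C([-1,0),\mc H^{s_+})$, and hence
\[
\mb w(t)=-\gamma\mb U(t,-1)\mb g=-\gamma|t|^{-1}\mb D_{|t|}^{-1}\mb g,\qquad t<0.
\]
Thus $|\gamma||t|^{-1}K(1,\mb g)=K(t,\mb w(t))=O(|t|^{-\omega})$ as $t\to0^-$. This forces $\gamma=0$, and $\mb w=0$ on $[-1,0]$.

For $0<t'\leq1$, the Duhamel formula and \eqref{Eq:Vw} now give $\|\mb w(t')\|_{s_-}=O((t')^{\frac14-\omega})$. By Proposition \ref{Prop:Forward}, $\mb w(t)=\mb U(t,t')\mb w(t')\to0$ as $t'\to0^+$, so $\mb w=0$. Finally, uniqueness for the sum of two admissible sequences shows that $\mc L$ is independent of $c$.
\end{proof}

\section{Nonlinear stability analysis}

\subsection{Estimates of the nonlinearity}

\begin{lemma}\label{Lem:Multi}
Let $\mb v^1,\mb v^2,\mb v^3$ lie in $\mc X_c(I)$ for some admissible $c$, and put $a^\nu_k:=\|\mb v^\nu\|_{k,I}$. Then
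\begin{align*}
|v^1v^2|_{j,I}&\lesssim\sum_\pi\sum_{l\geq j-3}\ \sum_{i\leq l}2^{-\theta(l-j)}2^{-\theta(l-i)}a_i^{\pi(1)}a_l^{\pi(2)},\\
|r^2v^1v^2v^3|_{j,I}&\lesssim\sum_\pi\sum_{l\geq j-3}\ \sum_{i\leq k\leq l}2^{-\theta(l-j)}2^{-\theta(l-i)}a_i^{\pi(1)}a_k^{\pi(2)}a_l^{\pi(3)},
\end{align*}
where $\pi$ runs through the permutations of the factors. Consequently,
\begin{equation}\label{Eq:Tame}
\|v^1v^2\|_{\mc Y_c}\lesssim\|\mb v^1\|_{\mc X_c}\|\mb v^2\|_{\mc X},\qquad\|r^2v^1v^2v^3\|_{\mc Y_c}\lesssim\|\mb v^1\|_{\mc X_c}\|\mb v^2\|_{\mc X}\|\mb v^3\|_{\mc X}.
\end{equation}
\end{lemma}

\begin{proof}
Expand each factor into dyadic pieces. By \eqref{Eq:Radial}, the resulting series converge absolutely and are dominated by a multiple of $r^{-4}m(r)^{-3\omega}$. This majorant is locally integrable and decays at infinity, so we may apply $P_j$ term by term.

Consider the term $r^2P_iv^1P_kv^2P_lv^3$ with $i\leq k\leq l$. Multiplication by $r^2$ is a differential operator on the Fourier side, so this term has frequencies $|\xi|\leq2^{l+3}$. It contributes to $P_j$ only if $l\geq j-3$. Since $\frac1{n-1}+\frac1q=\frac12$, H\"older's inequality, \eqref{Eq:Bernstein} and \eqref{Eq:Radial} bound its contribution by
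\[
2^{(s_c-1)j}\|P_iv^1\|_{L^2L^{n-1}}\|r^2P_kv^2\|_{L^\infty L^\infty}\|P_lv^3\|_{L^2L^q}\lesssim2^{-(s_c-1)(l-j)}2^{-\theta(l-i)}a^1_ia^2_ka^3_l.
\]
As $s_c-1\geq\frac12>\theta$, this proves the trilinear bound. The bilinear one is obtained by omitting the middle factor.

For \eqref{Eq:Tame}, note that each of $c_i,c_k,c_l$ is at most $2^{\omega(l-i)}2^{\omega|l-j|}c_j$. The sum over $k$ costs a factor $l-i+1$, and the remaining sums converge because $\omega<\theta$.
\end{proof}

Together with Lemma \ref{Lem:Profile}, this shows that for $\mb w,\tilde{\mb w}$ in the unit ball of $\mc X(I)$,
\begin{equation}\label{Eq:Lip}
\|N(w)-N(\tilde w)\|_{\mc Y_c}\lesssim\big(\|\mb w\|_{\mc X}+\|\tilde{\mb w}\|_{\mc X}\big)\|\mb w-\tilde{\mb w}\|_{\mc X_c}.
\end{equation}

\subsection{Existence of global solutions for small data}
Let $I=[-1,\infty)$. We first solve the equation with corrected data.

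\begin{proposition}\label{Prop:Fixed}
There are $\delta_0,\delta_1>0$ such that, for $\|\mb h\|_{\mc E}<\delta_1$, the equation
\begin{equation}\label{Eq:Fixed}
(\mb w,\gamma)=\mc L(\mb h,N(w))
\end{equation}
has exactly one solution with $\|\mb w\|_{\mc X}\leq\delta_0$. For two such data and every admissible $c$,
\begin{equation}\label{Eq:Diff}
\|\mb w-\tilde{\mb w}\|_{\mc X_c}+|\gamma-\tilde\gamma|/c_0\lesssim\|\mb h-\tilde{\mb h}\|_{\mc E_c}.
\end{equation}
If $c$ is bounded, then $\mb h\mapsto\mb w$ is a smooth map from $\{\mb h\in\mc E_c:\|\mb h\|_{\mc E}<\delta_1\}$ to $\mc X_c$. The same holds on $[0,\infty)$, with $\gamma=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{Prop:Linear} and \eqref{Eq:Lip}, we can choose $\delta_0$ so that, on the ball $\|\mb w\|_{\mc X}\leq\delta_0$, the first component of $\mc L(\mb h,N(w))$ has Lipschitz constant at most $\frac12$ in every $\mc X_c$-norm. For small $\delta_1$, the contraction principle in $\mc X$ gives a unique fixed point, and its norm is at most $\delta_0/2$. The Picard iterates starting from zero satisfy \eqref{Eq:Diff} by induction, and this bound passes to the limit for each $j$.

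If $c$ is bounded, then $\mc X_c\subset\mc X$, and $N:\mc X_c\to\mc Y_c$ is a continuous polynomial by \eqref{Eq:Tame}. The derivative of the fixed point map with respect to $\mb w$ has norm at most $\frac12$ on $\mc X_c$. Smoothness thus follows from the implicit function theorem and uniqueness.
\end{proof}

Next we remove the correction by choosing the blowup time.

\begin{theorem}\label{Thm:CoMain}
Let $\delta:=\|\mb f\|_{\mc E}>0$ be sufficiently small, and define the admissible sequence
\[
c_j:=\delta\,2^{-\omega|j|}+\sup_k2^{-\omega|j-k|}\|P_k\mb f\|_{s_c}.
\]
Then there are $T$ with $|T-1|\lesssim\delta$ and a solution $w$ of \eqref{Eq:Pert} on $I$ such that
\begin{equation}\label{Eq:Envelope}
\|\mb w\|_{j,I}+|Vw+N(w)|_{j,I}\lesssim c_j\leq2\delta,\qquad j\in\mathbb Z.
\end{equation}
\end{theorem}

\begin{proof}
For $T\in[\frac12,\frac32]$ let
\[
\mb h_T:=\mb D_T\mb f+\big[\mb v_*(-1/T)-\mb v_*(-1)-(1-1/T)\mb g\big].
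\]
The components of $\partial_t^2\mb v_*(t)$ are symbols of order $-4$, uniformly for $t\in[-2,-\frac12]$. By Taylor's formula, the bracket is therefore $O((T-1)^2)$ in $\mc H^{s_+}\cap\mc H^{s_-}$. Hence $\|\mb h_T\|_{\mc E}\lesssim\delta+(T-1)^2$. For $T$ near $1$, let $(\mb w_T,\gamma_T)$ be the solution of \eqref{Eq:Fixed} with data $\mb h_T$. By \eqref{Eq:Diff} with $\tilde{\mb h}=0$,
\[
|\gamma_T|\leq C_1\big(\delta+(T-1)^2\big).
\]

Each $P_j\mb h_T$ is continuous in $T$, and $\mb h_T$ is bounded in $\mc E$. So $T\mapsto\mb h_T$ is continuous in $\mc E_{c'}$ for the admissible sequence $c'_j=2^{\omega|j|}$. By \eqref{Eq:Diff}, $\gamma_T$ is continuous in $T$. For small $\delta$, the function $1-1/T+\gamma_T$ has opposite signs at $T=1\pm8C_1\delta$, so it vanishes at some $T$ in between.

For this $T$, the value $\mb w_T(-1)=\mb h_T-\gamma_T\mb g$ is the one prescribed in \eqref{Eq:Pert}. Moreover $\|\mb h_T\|_{\mc E_c}\lesssim1$. Hence \eqref{Eq:Envelope} follows from \eqref{Eq:Diff}, Lemma \ref{Lem:K} and \eqref{Eq:Lip}.
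\end{proof}

\subsection{Uniqueness}\label{Sec:Unique}
Let $E$ denote convolution with the forward fundamental solution of $\Box$. Let $F$, not necessarily radial, vanish for $t<t_1$, and let $\Sigma=(t_1,t_1+h)\times\R^n$. Then
\begin{equation}\label{Eq:Morawetz}
\|r^{-1}EF\|_{L^2(\Sigma)}\lesssim\|rF\|_{L^2(\Sigma)},\qquad\|r^{-1}EF\|_{L^2(\Sigma)}\lesssim h\|F\|_{L^2(\Sigma)}.
\end{equation}
The second bound combines the energy inequality with Hardy's inequality. For the first, recall that for $n\geq3$ the operators $r^{-1}(-\Delta-\zeta)^{-1}r^{-1}$ are bounded on $L^2(\R^n)$ uniformly in $\zeta\in\mathbb C\setminus[0,\infty)$; see \cite{KY89}. Plancherel's theorem in time then gives $\|e^{-\kappa t}r^{-1}EF\|_{L^2}\lesssim\|e^{-\kappa t}rF\|_{L^2}$, uniformly in $\kappa>0$. It remains to replace $F$ by $1_\Sigma F$, which does not change $EF$ on $\Sigma$, and to let $\kappa\to0$.

\begin{proposition}\label{Prop:Unique}
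There is $\varepsilon_1>0$ with the following property. Let $v,\tilde v$ be radial distributional solutions of \eqref{Eq:NLW} on $[0,\infty)\times\R^n$ with the same data. If
\[
r^2|v-u_T|\leq\varepsilon_1\quad\text{and}\quad r^2|\tilde v-u_{\tilde T}|\leq\varepsilon_1
\]
for some $T,\tilde T>0$, then $T=\tilde T$ and $v=\tilde v$.
\end{proposition}

\begin{proof}
Extend $z:=v-\tilde v$ by zero to $t<0$. Then $z=E(Wz)$, where
\[
W:=(n-4)\big[3(v+\tilde v)-r^2(v^2+v\tilde v+\tilde v^2)\big].
\]
Let $W_0$ be the same expression with $u_T,u_{\tilde T}$ in place of $v,\tilde v$. We have $|W-W_0|\lesssim\varepsilon_1r^{-2}$ and $|z|\lesssim r^{-2}$. Since $n\geq7$, it follows that $z/r\in L^2_{\rm loc}$.

\emph{Step 1: outside the future cone.} Let $\Gamma=\{0\leq t\leq t_0-|x-x_0|\}$ be a backward cone that contains neither $(T,0)$ nor $(\tilde T,0)$. Then $W_0$ is bounded on $\Gamma$. Suppose that $z=0$ on $\Gamma\cap\{t<t_1\}$, and let $\Gamma'=\Gamma\cap\{t_1<t<t_1+h\}$. On $\Gamma'$ we have $z=E(1_{\Gamma'}Wz)$, so \eqref{Eq:Morawetz} gives
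\[
\|z/r\|_{L^2(\Gamma')}\lesssim\Big(\varepsilon_1+h\sup_\Gamma r|W_0|\Big)\|z/r\|_{L^2(\Gamma')}.
\]
For small $\varepsilon_1$ and $h$, we get $z=0$ on $\Gamma'$. By iteration, $z=0$ on $\Gamma$.

In particular, $r^2|u_T-u_{\tilde T}|\leq2\varepsilon_1$ for $t<\min\{T,\tilde T\}$. If $T\neq\tilde T$, we let $t\to\min\{T,\tilde T\}$ and then $r\to0$, and obtain $\alpha\leq2\varepsilon_1$, which is false. So $T=\tilde T$. After translating $(T,0)$ to the origin, we have $W_0=V$, and $z$ is supported in $\{r\leq t\}$.

\emph{Step 2: inside the future cone.} Fix $t_1>0$, and put
\[
\|F\|_*:=\|t^{-3/4}F\|_{L^2((0,t_1)\times\R^n)}.
\]
By the support property, $\|z(t)/r\|_{L^2}\lesssim t^{(n-6)/2}=O(t^{1/2})$ on $(0,t_1)$. Hence $\|z/r\|_*<\infty$. Write $z=z_0+z_1$ with $z_0=E((W-V)z)$ and $z_1=E(Vz)$. On $(0,t_1)$, the weight $t^{-3/2}$ is a positive superposition of the functions $1_{(0,h)}$, $h\leq t_1$. So \eqref{Eq:Morawetz} yields
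\[
\|z_0/r\|_*\lesssim\varepsilon_1\|z/r\|_*.
\]

Next, $|V|\lesssim(tr)^{-1}$. Thus $\|Vz(t)\|_{L^2}=O(t^{-1/2})$, and $\|\mb z_1(t)\|_1=O(t^{1/2})$ by the energy inequality. We also have $\Box z_1-Vz_1=Vz_0$. We apply Duhamel's formula for $\mb U$ from an initial time that tends to $0$, and use Proposition \ref{Prop:Forward} with $s=1$. The initial term disappears in the limit, and we obtain
\[
t^{-1/4}\|\mb z_1(t)\|_1\lesssim\int_0^t(t'/t)^{1/8}\,(t')^{-1/4}\|z_0(t')/r\|_{L^2}\,\frac{dt'}{t'}.
\]
Hardy's inequality in $x$ and Young's inequality in $L^2(dt/t)$ give $\|z_1/r\|_*\lesssim\|z_0/r\|_*$. Altogether $\|z/r\|_*\lesssim\varepsilon_1\|z/r\|_*$, with a constant independent of $t_1$. Hence $z=0$.
\end{proof}

\subsection{Upgrade to classical solutions}
In this subsection $\mb f\in C_c^\infty\times C_c^\infty$, and $w$ is the solution from Theorem \ref{Thm:CoMain}. Constants may depend on $\mb f$. By \eqref{Eq:Envelope},
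\[
\mb w\in\mc X_c(I)\quad\text{for}\quad c_j:=2^{-\omega j_+},
\]
and we use this sequence $c$ below.

\begin{proposition}\label{Prop:Before}
The function $w$ is smooth on $[-1,0)\times\R^n$. For every $s>s_c+\omega$ and $t\in[-1,0)$ we have $|t|^{s-s_c}\|\mb w(t)\|_s\lesssim|t|^\omega$.
\end{proposition}

\begin{proof}
We claim that for every $M\geq0$,
\begin{equation}\label{Eq:Boot}
\|\mb w\|_{j,[-1,t]}\lesssim_M2^{-\omega j_+}\jb{2^jt}^{-M},\qquad j\in\mathbb Z,\quad t\in[-1,0).
\end{equation}
This is known for $M=0$. We assume it for $M$ and prove it for $M+\omega$. The function $Vw+N(w)$ is a linear combination of
\[
v_*w,\quad w^2,\quad r^2v_*^2w,\quad r^2v_*w^2,\quad r^2w^3,
\]
and we apply Lemma \ref{Lem:Multi} on $[-1,t]$. By Lemma \ref{Lem:Profile} and since $|t|\leq1$, both $\|\mb w\|_{k,[-1,t]}$ and $\|\mb v_*\|_{k,[-1,t]}$ are $O(\jb{2^kt}^{-\omega})$, and in particular bounded. Let $i$ and $l$ be the lowest and the highest frequency index in a given term.

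If the factor with index $l$ is $w$, we use the induction hypothesis for it. For the lowest factor we use $\jb{2^it}^{-\omega}\leq2^{\omega(l-i)}\jb{2^lt}^{-\omega}$.

If the factor with index $l$ is $v_*$, we bound it by $\jb{2^lt}^{-M-\omega}$. Some other factor is then $w$, and it is $O(2^{\omega(l-i)}2^{-\omega l_+})$.

In both cases the product of the dyadic norms is
\[
O\big(2^{\omega(l-i)}\,2^{-\omega l_+}\jb{2^lt}^{-M-\omega}\big).
\]
Summing, we get $|Vw+N(w)|_{j,[-1,t]}\lesssim2^{-\omega j_+}\jb{2^jt}^{-M-\omega}$. The components of $\mb w(-1)$ are symbols of order $-4$, so $\|P_j\mb w(-1)\|_{s_c}$ obeys the same bound. Now \eqref{Eq:Strichartz} completes the induction.

For $s>s_c+\omega$ and $M>s-s_c$, estimate \eqref{Eq:Boot} gives
\[
|t|^{s-s_c}\|\mb w(t)\|_s\lesssim|t|^\omega\sum_j(2^j|t|)^{s-s_c-\omega}\jb{2^jt}^{-M}\lesssim|t|^\omega.
\]
It also shows that $\mb w$ is continuous on $[-1,0)$ in all these norms. Smoothness follows from the Sobolev embedding and the equation.
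\end{proof}

\begin{proposition}\label{Prop:After}
The function $v_*+w$ is of class $C^\infty$ on $(I\times\R^n)\setminus\{t=r\}$, and of class $C^1$ on $(I\times\R^n)\setminus\{(0,0)\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the scaling vector field.} For $\la\in(\frac12,1)$, the function $w_\la(t,x):=\la^2w(\la t,\la x)$ solves the same equation as $w$ on $I$, and $\|\mb w_\la\|_{\mc X}\lesssim\|\mb w\|_{\mc X}$. If $\delta$ is small, $(\mb w_\la,0)$ is therefore the solution of \eqref{Eq:Fixed} with $\mb h=\mb D_\la\mb w(-\la)$.

For $t<0$ the function $w$ is smooth. By finite speed of propagation, it equals $v_*(t+1-1/T,x)-v_*(t,x)$ for large $r$. Hence $\la\mapsto\mb D_\la\mb w(-\la)$ is smooth with values in $\mc H^{s_+}\cap\mc H^{s_-}\subset\mc E_c$. By Proposition \ref{Prop:Fixed}, the map $\la\mapsto\mb w_\la\in\mc X_c$ is smooth.

Let $Z:=t\partial_t+x\cdot\nabla+2$, so that $\la\partial_\la w_\la=(Zw)_\la$ and $Zv_*=0$. Put $v_k:=Z^k(v_*+w)$. By \eqref{Eq:Radial}, on $\{t>-\frac12\}$ we have
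\[
|Z^kw|\lesssim_kr^{-2}\min\{1,r^\omega\},\qquad r^2|v_k|\lesssim_k1.
\]
Differentiating $\Box(v_*+w_\la)=N_0(v_*+w_\la)$ in $\la$ shows that $\Box v_k=G_k$, where $G_k$ is a linear combination of products $v_iv_j$ and $r^2v_iv_jv_l$.

\emph{Step 2: the region $r<t$.} Near a point of this region, and for large $L>0$, the operator $\Box-LZ^2$ is elliptic on $\R^{1+n}$. Indeed, its principal symbol is $|\xi|^2-\xi_0^2+L(t\xi_0+x\cdot\xi)^2$, and $|\xi|^2-\xi_0^2$ is positive definite on the hyperplane $t\xi_0+x\cdot\xi=0$. We have
\[
(\Box-LZ^2)v_k=G_k-Lv_{k+2}.
\]
Suppose that all $v_k$ are locally $O(r^{-a})$ in this region, with $0<a<2$. By Step 1 this is so for $a=2-\omega$. Then the right-hand side is locally $O(r^{-2a})$.

A local parametrix has a kernel of size $O(|(t-t',x-x')|^{1-n})$, whose integral in $t'$ is $O(|x-x'|^{2-n})$. Since $2a<n$, it follows that all $v_k$ are locally $O(r^{2-2a})$ if $a>1$, locally $O(1+|\ln r|)$ if $a=1$, and locally bounded if $a<1$. The map $a\mapsto2a-2$ doubles the distance to $2$. So after finitely many steps all $v_k$ are locally bounded. Interior $W^{2,p}$ and Schauder estimates, applied to all $k$ simultaneously, then give smoothness.

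\emph{Step 3: the region $r>|t|$, $t>-\frac12$.} Here all $v_k$ are locally bounded. Regard $\Box+LZ^2$ as an operator in the two variables $(t,r)$. Its principal symbol is $\xi_1^2-\xi_0^2-L(t\xi_0+r\xi_1)^2$, which is locally negative definite for large $L$. Smoothness follows as at the end of Step 2. Together with Proposition \ref{Prop:Before}, this proves the first claim.

Finally, $\mb w\in C(I,\mc H^s)$ for $s=s_c+\frac\omega2>\frac32$. By the one-dimensional Sobolev embedding, $w$, $\partial_tw$ and $\partial_rw$ are continuous on $\{r>0\}$. This proves the second claim.
\end{proof}

\section{Back to Yang-Mills fields: Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
If $\delta=0$, take $A=A_1$. Otherwise let $T$, $w$ and $c$ be as in Theorem \ref{Thm:CoMain}, and let $A$ be the field whose profile is given by \eqref{Eq:Ansatz}. Then $B[t]$ corresponds to $\mb D_{1/T}\mb w(t/T-1)$. Part (i) follows from \eqref{Eq:Envelope} and \eqref{Eq:Radial}. Part (ii) is Proposition \ref{Prop:Unique}, after decreasing $\varepsilon$.

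If $\mb f\in\mc B_p$, then $\|c\|_{\ell^p}\lesssim\|\mb f\|_{\mc B_p}$ by Young's inequality. By \eqref{Eq:Envelope} and Duhamel's formula, each $P_j\mb U_0(-t)\mb w(t)$ is continuous in $\mc H^{s_c}$, has norm $O(c_j)$, and converges as $t\to\infty$. This gives the bound in (iii), and continuity and scattering follow by dominated convergence in $j$. Since $c_j\to0$ as $j\to\infty$, estimate \eqref{Eq:Radial} gives \eqref{Eq:Pointwise}.

Finally, let $p=2$. We have $\mb w(t)\to\mb w(0)$ in $\mc H^{s_c}$ as $t\to0$. Write $\mb w(0)$ as the sum of an element of $\mc H^{s_c}\cap\mc H^{s_+}$ and an element that is arbitrarily small in $\mc H^{s_c}$. The dilations $\mb D_\la$ are isometries of $\mc H^{s_c}$, and they tend to zero on $\mc H^{s_+}$ as $\la\to0$. Hence $\mb D_{|t|}\mb w(t)\to0$ in $\mc H^{s_c}+\mc H^{s_+}$. The corresponding space of forms embeds into $H^{s_c}\times H^{s_c-1}(\B_R^d)$, because $s_+<\frac d2$. This proves \eqref{Eq:Local}.
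\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Smooth}]
The regularity statement is Proposition \ref{Prop:After}, and \eqref{Eq:Rate} is Proposition \ref{Prop:Before}. The left-hand side of \eqref{Eq:Rate} controls the $\dot H^s$-norm of $(T-t)A(t,(T-t)\,\cdot)-\Phi$. Taking $s=\frac{d\pm1}2$ gives uniform convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Local}]
Let $v$ and $T\leq\frac32$ belong to the compactly supported pair. On $[0,T]\times\{r\geq\frac14\}$ the function $v$ is smooth, and it equals $u_1$ for large $r$. So $v$ and $r^2v$ are bounded there, together with all their derivatives. Let $\zeta$ be a smooth radial function that vanishes for $r\leq\frac14$ and equals $1$ for $r\geq\frac12$. We solve
\[
\Box z=(n-4)\,\zeta\,\big[(6v-3r^2v^2)z+3(1-r^2v)z^2-r^2z^3\big],
\]
with data equal to the difference of the two pairs. These data are Schwartz functions supported in $r\geq2$.

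Radial functions satisfy $\|rz\|_{L^\infty(r\geq1/4)}\lesssim\|z\|_{H^1}$. By Moser's inequality on unit intervals in $r$, the right-hand side is locally Lipschitz on radial $H^k$ for each integer $k\geq1$, and its norm is $O((1+\|z\|_{H^1})^2\|z\|_{H^k})$. So a smooth solution exists, in all $H^k$, as long as its $H^1$-norm stays bounded. It is supported in $r\geq2-t\geq\frac12$, where $\zeta=1$. The energy
\[
e(t):=\int_{\R^n}\Big((\partial_tz)^2+|\nabla z|^2+z^2+\tfrac{n-4}2r^2z^4\Big)\,dx
\]
therefore satisfies $e'\lesssim\int|\partial_tz|(|z|+z^2)\,dx\lesssim e$. Hence $z$ exists on $[0,T]$ and is bounded in every $H^k$.

The function $v+z$ is the required solution, and it is the only classical one by the usual local energy argument. The contribution of $z$ to \eqref{Eq:Rate} is $O((T-t)^{s-s_c})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Sharp}]
(i) Let $\chi\in C_c^\infty(\R^d)$ be radial and equal to $1$ on $\B_2^d$. For small $\la>0$ consider the perturbation $\chi(\cdot/\la)(A_\la[0]-A_1[0])$. By scaling, its $H^s\times H^{s-1}$-norm is $O(\la^{s_c-s})$. As long as the classical solution exists, it equals $A_\la$ in the backward light cone of $(\la,0)$. So its lifespan is at most $\la$.

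(ii) The pair $\mb h=(\kappa r^{-2},0)$ lies in $\mc E$, with norm $O(\kappa)$. For small $\kappa>0$, Proposition \ref{Prop:Fixed} gives a solution $w$ on $[0,\infty)$ with $\mb w(0)=\mb h$ and $\|\mb w\|_{\mc X}\lesssim\kappa$. Each rescaling $w_\la$, $\la>0$, has the same data, and its norm is $O(\kappa)$ uniformly in $\la$. By uniqueness, $w_\la=w$. Moreover $w\neq0$, because $\mb w(0)\neq0$.

Since $\partial_tw(0)=0$, the function $v(t,x):=(v_*+w)(|1-t|,x)$ solves \eqref{Eq:NLW} in distributions. Its data differ from those of $u_1$ by $O(\kappa)$ in $\mc B_\infty$, and $r^2|v-u_1|\lesssim\kappa$. By Theorem \ref{Thm:Main}(ii), it is the solution of that theorem, with $T=1$. It is self-similar for $t<1$, and its profile differs from $\Phi$.
\end{proof}

\end{document}
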